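\documentclass[leqno,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\I{{\mathcal I}}
\def\J{{\mathcal J}}
\def\1{{\mathbf 1}}
\def\si{{\sigma}}
\newcommand{\dd}{\mathrm{d}}
\numberwithin{equation}{section}

\begin{document}

\title[On the norm of the $k$-plane transform]{On the norm of the $k$-plane transform: from the endpoint exponents to the Baernstein--Loss conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the norm of the $k$-plane transform on $\R^d$ from $L^p$ to $L^q$, $1<q\le d+1$. Baernstein and Loss conjectured in 1997 that it is attained by an explicit algebraic profile. We prove this conjecture for the X-ray transform in every dimension, and for the $k$-plane transform whenever $d\ge 2^{k+1}-2$. In the other dimensions, we prove it for $q\le 1+d/2$, for $q\ge 2^k$, and for every integer $q$. Two of the arguments are related to the endpoint exponents: a mass transport proof to the logarithmic limit $q\to1$, and a classification of radial solutions to the additional symmetry at $q=d+1$. The third one is a rearrangement inequality for non-integer powers.
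\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, $1\le k\le d-1$ and $m=d-k$. We study the $k$-plane transform
\[
Tf(F,y)=\int_{F^\perp}f(y+z)\,\dd z,\qquad y\in F,
\]
where $F$ ranges over the $m$-dimensional subspaces of $\R^d$. This is the X-ray transform for $k=1$, and the Radon transform for $k=d-1$. Denoting by $\dd F$ the rotation invariant probability measure on the Grassmannian, we are interested in the best constant in
\begin{equation}\label{eq:main}
\|Tf\|_q:=\Big(\iint|Tf(F,y)|^q\,\dd y\,\dd F\Big)^{1/q}\le C\|f\|_{p}.
\end{equation}
Scaling imposes $d/p=m/q+k$. Under this condition, \eqref{eq:main} holds for $1\le q\le d+1$, as proven in \cite{Ch84} after the works \cite{OS82,Dr83}. We parametrize the exponents by
\begin{equation}\label{eq:pq}
q=1+d\si,\qquad p=\frac{1+d\si}{1+k\si},\qquad 0<\si\le 1.
\end{equation}
Baernstein and Loss \cite{BL97} conjectured that for all such exponents, the best constant is attained by
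\begin{equation}\label{eq:fsi}
f_\si(x)=\big(1+\si|x|^2\big)^{-\frac1{2\si}-\frac k2}.
\end{equation}
They proved this for $q=2$, where \eqref{eq:main} reduces to Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Li83}, and for $k=2$ with $q$ an integer. The endpoint $q=d+1$ was settled in \cite{Ch14} for the Radon transform and in \cite{Dro14} for every $k$; the corresponding extremizers were classified in \cite{Ch14,Fl16}. All these proofs write $\|Tf\|_q^q$ as a multilinear form in $f$. To our knowledge, the conjecture was not known for any non-integer value of $q$, even in the plane.

Our parametrization by $\si$ and the scale in \eqref{eq:fsi} follow the approach of Carles, Chauleur, Ferriere and Pelinovsky \cite{CCFP} to the ground states of $-\Delta\phi+\phi=\phi^{2\si+1}$. There, the power is treated as a parameter, and the equation is rescaled so that each endpoint has an explicit limit: a Gaussian, solving a logarithmic equation, as $\si\to0$, and an algebraic soliton, with an additional symmetry, at the critical power. The neighboring powers are then studied through the linearized operators at these limits. The family \eqref{eq:main} has two endpoints of the same nature.

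As $\si\to0$, both sides of \eqref{eq:main} tend to $\|f\|_1$ for $f\ge0$, and the scale in \eqref{eq:fsi} is chosen so that $f_\si\to e^{-|x|^2/2}$. The first nontrivial order in $\si$ is the logarithmic inequality
\begin{equation}\label{eq:log}
\int \mathrm{h}\big(Tf(F,\cdot)\big)\,\dd F\ge\frac md\,\mathrm{h}(f),\qquad \mathrm{h}(f)=-\int f\ln f,
\end{equation}
for probability densities $f$. This is a known entropic Brascamp--Lieb inequality (see \cite{CC09}), which can be proven by mass transport. We show that such a proof can be deformed to cover all $\si\le 1/2$.

At $\si=1$, the inequality \eqref{eq:main} is invariant under projective transformations. Their generators belong to the kernel of the linearized operator at any extremizer. The invariance is lost for $\si\ne1$, but we show that at a radial solution, these elements of the kernel persist. This determines the radial decreasing solutions for every $\si$.

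In contrast with \cite{CCFP}, our arguments involve no error term, and we use no estimate from that paper. What remains to be done for $\si>1/2$ is the reduction to radial functions, which requires a new rearrangement inequality.

The results are stated in Section~\ref{sec:main}. Section~\ref{sec:transport} deals with the range $\si\le1/2$, Section~\ref{sec:radial} with radial solutions, and Section~\ref{sec:sym} with symmetrization. The proof of the main theorem is completed in Section~\ref{sec:end}.

\smallskip
{\bf Notations.} We write $P_F$ for the orthogonal projection onto $F$, and $A_F=P_FA|_F$ for a $d\times d$ matrix $A$. Conjugate exponents are denoted by $p'$, $q'$. Since $|Tf|\le T|f|$, we only consider $f\ge0$ in \eqref{eq:main}, and $f^*$ is the symmetric decreasing rearrangement of $f$. We set
\[
\alpha=\frac1{2\si},\qquad \beta=\frac m2,\qquad \gamma=\frac k2,
\]
so that $q-1=(\beta+\gamma)/\alpha$ and $p-1=\beta/(\alpha+\gamma)$. Finally,
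\[
Z_n=\int_{\R^n}(1+|x|^2)^{-\alpha-n/2}\dd x=\int_{\zeta\in\R^n,\,|\zeta|<1}(1-|\zeta|^2)^{\alpha-1}\dd\zeta=\frac{\pi^{n/2}\,\Gamma(\alpha)}{\Gamma(\alpha+n/2)}.
\]

\section{Main results}\label{sec:main}

For $f=(1+|x|^2)^{-\alpha-\gamma}$, which is a dilation of $f_\si$, we have $Tf=Z_k(1+|y|^2)^{-\alpha}$, $\|f\|_p^p=Z_d$ and $\|Tf\|_q^q=Z_k^{q-1}Z_d$. The conjectured constant is therefore
\begin{equation}\label{eq:Csi}
C_\si:=\frac{\|Tf_\si\|_q}{\|f_\si\|_p}=Z_k^{\frac1{q'}}Z_d^{\frac1q-\frac1p}
=\left(\frac{\Gamma(\alpha)^\beta\,\Gamma(\alpha+\beta+\gamma)^\gamma}{\Gamma(\alpha+\gamma)^{\beta+\gamma}}\right)^{\frac1{\alpha+\beta+\gamma}}.
\end{equation}

\subsection{The sharp constant}

\begin{theorem}\label{theo:main}
Let $1\le k\le d-1$, and let $p,q$ be given by \eqref{eq:pq}. Assume that one of the following holds:
\begin{itemize}
\item[(i)] $q\le 1+d/2$;
\item[(ii)] $q\ge2^k$;
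\item[(iii)] $q$ is an integer.
\end{itemize}
Then $\|Tf\|_q\le C_\si\|f\|_p$ for all $f\in L^p(\R^d)$, with equality for $f=f_\si$.
\end{theorem}

The ranges (i) and (ii) cover all exponents when $2^k\le1+d/2$.

\begin{corollary}
The Baernstein--Loss conjecture is true, for all $1<q\le d+1$, whenever $d\ge2^{k+1}-2$. In particular, it is true for the X-ray transform in every dimension $d\ge2$.
\end{corollary}

For $k\ge2$ and $d<2^{k+1}-2$, the non-integer exponents with $1+d/2<q<2^k$ are not covered by our proof. We also do not classify the non-radial extremizers.

Case (i) is proven directly. Cases (ii) and (iii) follow from the next two theorems.

\subsection{Radial solutions}

We regard a radial function $f$ as a function of $t=|x|^2$, and $Tf$ as a function of $s=|y|^2$. Up to constant factors, $T$ and its adjoint become
\begin{equation}\label{eq:IJ}
\I f(s)=\int_s^\infty f(t)(t-s)^{\gamma-1}\dd t,\quad
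\J g(t)=\int_0^1g(t\theta)(1-\theta)^{\gamma-1}\theta^{\beta-1}\dd\theta,
\end{equation}
and the measures become $t^{\beta+\gamma-1}\dd t$ and $s^{\beta-1}\dd s$. A radial extremizer $f\ge0$ solves the Euler--Lagrange equation
\begin{equation}\label{eq:EL}
\J\big((\I f)^{q-1}\big)=\lambda f^{p-1},\qquad\lambda>0.
\end{equation}

\begin{theorem}\label{theo:radial}
Let $\si\in(0,1]$. Every nonzero, nonnegative, nonincreasing solution $f\in L^p(t^{\beta+\gamma-1}\dd t)$ to \eqref{eq:EL} has the form $f(t)=c\,(R+t)^{-\alpha-\gamma}$, with $c,R>0$.
\end{theorem}

\subsection{Symmetrization}

\begin{theorem}\label{theo:sym}
Let $p,q$ be given by \eqref{eq:pq}. If $q\ge2^k$, or if $q$ is an integer, then $\|Tf\|_q\le\|Tf^*\|_q$ for every nonnegative $f\in L^p(\R^d)$.
\end{theorem}

The case of integers is due to Christ \cite{Ch84}. We include it in the proof, since it takes only a few lines. The case of non-integer exponents is new.

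\section{From the limit $\si\to0$ to the range $\si\le1/2$}\label{sec:transport}

\subsection{The logarithmic case}

We first sketch a proof of \eqref{eq:log}, which serves only as a guide. Write a random vector with density $f$ as $X=\nabla\varphi(Y)$, where $Y$ is a standard Gaussian and $\varphi$ is convex, and let $A=\nabla^2\varphi(Y)$. Conditioning on $P_{F^\perp}Y$ gives
\[
\mathrm h(P_FX)\ge\mathrm h(P_FY)+\mathbb E\ln\det A_F,\qquad \mathrm h(X)=\mathrm h(Y)+\mathbb E\ln\det A,
\]
and one concludes with $\int\ln\det A_F\,\dd F\ge\frac md\ln\det A$. Arguments of this type appear in \cite{Ri17,Co19}. The use of transport for Brascamp--Lieb inequalities goes back to \cite{Ba98}, and for inequalities with algebraic extremizers to \cite{CNV04}.

For $\si>0$, we replace conditioning by H\"older's inequality along the slices parallel to $F$. We replace the Gaussian by the image of $f_\si^p\,\dd x$ under the map $x\mapsto x/\sqrt{1+\si|x|^2}$. Its density is proportional to $(1-\si|\zeta|^2)_+^{\alpha-1}$, which tends to $e^{-|\zeta|^2/2}$ as $\si\to0$. Below, we rescale it to the unit ball $B\subset\R^d$.

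\subsection{Two lemmas}

The first lemma gathers results from \cite{Br91,Mc95,Mc97}. Hessians of convex functions are understood in the sense of Alexandrov, and exist almost everywhere.

\begin{lemma}\label{lem:OT}
{\rm(i)} Let $\nu,\rho$ be probability densities on $\R^d$, with $\{\nu>0\}=B$. There is a convex function $\varphi$ on $B$ whose gradient pushes $\nu$ forward to $\rho$, and $\rho(\nabla\varphi)\det\nabla^2\varphi=\nu$ almost everywhere in $B$.

{\rm(ii)} If $\psi$ is convex on an open convex set $U\subset\R^n$, and $G\ge0$ is a Borel function, then $\int_UG(\nabla\psi)\det\nabla^2\psi\le\int_{\R^n}G$.
\end{lemma}

The second one is classical too, see \cite{FT71}.

\begin{lemma}\label{lem:det}
If $A$ is a positive definite symmetric matrix, then
\[
\int(\det A_F)^{-d/2}\,\dd F=(\det A)^{-m/2}.
\]
\end{lemma}

\begin{proof}
The integral of $e^{-\operatorname{tr}X^TAX}$ over the $d\times m$ matrices $X$ is $c\,(\det A)^{-m/2}$. Write $X=UQ$, where the columns of $U$ form an orthonormal basis of the range $F$ of $X$, and $Q$ is an $m\times m$ matrix. Then $\dd X=c'|\det Q|^{d-m}\dd Q\,\dd F$. The change of variables $Q\mapsto A_F^{-1/2}Q$ shows that the integral in $Q$ is $c''(\det A_F)^{-d/2}$. The constants are identified by taking $A=\mathrm{Id}$.
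\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}, case (i)}

Here $\si\le1/2$. Let $f\ge0$ with $\|f\|_p=1$, and let $g(F,y)\ge0$ be a Borel function with $\|g\|_{q'}=1$. For $\zeta\in B$, set
\[
\delta=1-|\zeta|^2,\qquad\delta_F=1-|P_{F^\perp}\zeta|^2,\qquad\nu=\delta^{\alpha-1}/Z_d.
\]
Let $\varphi$ be given by Lemma~\ref{lem:OT} with $\rho=f^p$, and let $A=\nabla^2\varphi$, which is positive definite almost everywhere. Since $f^{1-p}(\nabla\varphi)=(\det A/\nu)^{1/p'}$,
\[
\langle Tf,g\rangle=\iint f(x)g(F,P_Fx)\,\dd x\,\dd F
=\iint\nu^{1/p}(\det A)^{1/p'}g(F,P_F\nabla\varphi)\,\dd\zeta\,\dd F.
\]
We use H\"older's inequality with the weight $W=\delta_F^{\alpha-1}\det A_F$. As $q/p'=m\si$ and $q/q'=d\si$, we get $\langle Tf,g\rangle\le E_1^{1/q'}E_2^{1/q}$, where
\[
E_1=\iint g(F,P_F\nabla\varphi)^{q'}W\,\dd\zeta\,\dd F,\qquad
E_2=\iint\nu^{q/p}(\det A)^{m\si}W^{-d\si}\,\dd\zeta\,\dd F.
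\]

Fix $F$. On a slice $\{P_{F^\perp}\zeta=\zeta'\}$, the function $\delta_F$ is constant, and $\varphi$ is convex, with gradient $P_F\nabla\varphi$ and Hessian $A_F$. Lemma~\ref{lem:OT}(ii) and Fubini's theorem yield
\[
E_1\le\|g\|_{q'}^{q'}\int_{\zeta'\in\R^k,\,|\zeta'|<1}(1-|\zeta'|^2)^{\alpha-1}\dd\zeta'=Z_k.
\]

Now fix $\zeta$, and let $M=\mathrm{Id}+\zeta\zeta^T/\delta$. We have $\det M=1/\delta$ and $\det M_F=\delta_F/\delta$. Since $(\alpha-1)\si=\frac12-\si$,
\[
W^{-d\si}=\delta^{-(\alpha-1)d\si}\big[(\det A_F)^{-d/2}\big]^{2\si}\big[(\det M_F)^{-d/2}\big]^{1-2\si}.
\]
The exponents $2\si$ and $1-2\si$ are nonnegative, and this is the only place where $\si\le1/2$ is used. H\"older's inequality in $F$ and Lemma~\ref{lem:det} give
\[
\int W^{-d\si}\dd F\le\delta^{-(\alpha-1)d\si}(\det A)^{-m\si}\,\delta^{(\alpha-1)m\si}=(\det A)^{-m\si}\,\delta^{-(\alpha-1)k\si}.
\]
The powers of $\det A$ cancel in $E_2$. As $q/p=1+k\si$, we find
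\[
E_2\le Z_d^{-q/p}\int_B\delta^{\alpha-1}\dd\zeta=Z_d^{1-q/p}.
\]
In view of \eqref{eq:Csi}, $\langle Tf,g\rangle\le C_\si$, and we conclude by duality. \qed

\section{From the endpoint $\si=1$ to the radial solutions}\label{sec:radial}

In this section, $f$ is as in Theorem~\ref{theo:radial}, and
\[
h=\I f,\qquad g=h^{q-1},\qquad H=\J g=\lambda f^{p-1}.
\]
The constants $c,C>0$ may depend on $f$. Monotonicity and $f\in L^p$ imply $f(t)\le Ct^{-\gamma-\beta/q}$, because $(\beta+\gamma)/p=\gamma+\beta/q$. From
\begin{equation}\label{eq:hscal}
h(s)=s^\gamma\int_1^\infty f(s\theta)(\theta-1)^{\gamma-1}\dd\theta,
\end{equation}
we infer $h(s)\le Cs^{-\beta/q}$ and $g(s)\le Cs^{-\beta/q'}$. The functions $h$, $g$ and $H$ are nonincreasing, and continuous by dominated convergence. Since $g>0$ near $0$, we have $H>0$ everywhere. So we may take $f$ continuous, and all four functions are positive on $(0,\infty)$.

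\subsection{Regularity}

\begin{lemma}\label{lem:reg}
The functions $f,g,h,H$ are locally absolutely continuous on $(0,\infty)$, and almost everywhere,
\begin{equation}\label{eq:deriv}
h'=\I(f'),\qquad tH'=\J(sg').
\end{equation}
Moreover, $a:=-tf'/f$ and $b:=-sg'/g$ are nonnegative and bounded.
\end{lemma}

\begin{proof}
Let $\mu=-\dd f$, which is a positive measure. Tonelli's theorem gives
\[
h(s)=\frac1\gamma\int_s^\infty(t-s)^\gamma\dd\mu(t)=\int_s^\infty\int_{s'}^\infty(t-s')^{\gamma-1}\dd\mu(t)\,\dd s'.
\]
Thus $h$, and so $g$, is locally absolutely continuous. By Tonelli's theorem again, the same holds for $H$, hence for $f$, and \eqref{eq:deriv} follows.

Since $g$ is nonincreasing, $H(t)$ is comparable to $t^{-\beta}\int_0^tg(s)s^{\beta-1}\dd s$. Therefore $H(2t)\ge cH(t)$, and $f(2t)\ge cf(t)$. It follows that
\begin{equation}\label{eq:doubling}
\int_t^{2t}a(t')\frac{\dd t'}{t'}\le C,\qquad s^\gamma f(s)\le Ch(s),\qquad g(t/2)\le CH(t).
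\end{equation}
We view $a$ and $b$ as functions of $\ln t$ and $\ln s$, and set $\chi(r)=|r|^{-1/2}\1_{|r|\le\ln2}$. In
\[
-sh'(s)=s\int_s^\infty(t-s)^{\gamma-1}(-f'(t))\,\dd t,
\]
the region $t<2s$ contributes at most $Cs^\gamma f(s)\,\chi*a$, because $\gamma\ge1/2$. After an integration by parts, the region $t>2s$ contributes
\[
s^\gamma f(2s)+(\gamma-1)s\int_{2s}^\infty(t-s)^{\gamma-2}f(t)\,\dd t\le Ch(s).
\]
Hence $b\le C(1+\chi*a)$. Similarly, in
\[
-tH'(t)=\int_0^1b(t\theta)g(t\theta)(1-\theta)^{\gamma-1}\theta^{\beta-1}\dd\theta,
\]
the region $\theta>1/2$ contributes at most $Cg(t/2)\,\chi*b$, and the region $\theta<1/2$ at most
\[
-C\int_0^{1/2}\theta^\beta\,\partial_\theta\big(g(t\theta)\big)\,\dd\theta\le C\beta\int_0^{1/2}\theta^{\beta-1}g(t\theta)\,\dd\theta\le CH(t).
\]
Hence $a\le C(1+\chi*b)$. Iterating, we get $a\le C(1+\chi*\chi*\chi*\chi*a)$. As $\chi\in L^{4/3}$, this fourfold convolution is bounded by Young's inequality, and it has compact support. The first estimate in \eqref{eq:doubling} shows that $a$ is bounded, and then so is $b$.
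\end{proof}

\subsection{The linearized operator}

Introduce
\begin{equation}\label{eq:L}
L\phi=\frac{q-1}{\lambda(p-1)}\,f^{2-p}\,t^{-1}\J\big(s\,h^{q-2}\,\I\phi\big).
\end{equation}
The equation $L\phi=\phi$ is the linearization of the Euler--Lagrange equation on $\R^d$, in the direction $x_1\phi(|x|^2)$. This interpretation is not needed below, but it suggests two solutions,
\[
\phi_1=-f',\qquad\phi_2=tf'+(\alpha+\gamma)f.
\]
The first one comes from translations. The second one corresponds to $x_1(x\cdot\nabla+k+1/\si)f$, which for $\si=1$ is the action of a generator of the projective group.

\begin{lemma}\label{lem:kernel}
For every $\si\in(0,1]$, we have $L\phi_1=\phi_1$ and $L\phi_2=\phi_2$.
\end{lemma}

\begin{proof}
Let $\psi_1=-g'$ and $\psi_2=sg'+(\beta+\gamma)g$. Differentiating \eqref{eq:hscal}, which is allowed by Lemma~\ref{lem:reg}, we find $sh'+\alpha h=\I\phi_2$. Together with \eqref{eq:deriv} and $(q-1)\alpha=\beta+\gamma$, this yields
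\begin{equation}\label{eq:lin1}
\psi_j=(q-1)h^{q-2}\,\I\phi_j,\qquad j=1,2.
\end{equation}
Next, $\theta^\beta(1-\theta)^\gamma g(t\theta)$ vanishes at $\theta=0$ and $\theta=1$. Integrating its derivative, we get
\[
\J(sg'+\beta g)=t^{-1}\J(s\psi_2).
\]
By \eqref{eq:deriv}, the left hand side is $tH'+\beta H$, and $-H'=t^{-1}\J(s\psi_1)$. Since $H=\lambda f^{p-1}$ and $\beta=(p-1)(\alpha+\gamma)$, these two identities read
\[
\lambda(p-1)f^{p-2}\phi_j=t^{-1}\J(s\psi_j),\qquad j=1,2.
\]
The lemma follows from \eqref{eq:lin1}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:radial}}

We show that $\phi_2$ is a multiple of $\phi_1$. The argument is of Perron--Frobenius type, as in the usual proofs of nondegeneracy of ground states (see e.g. \cite{CGNT07}). With $w=f^{p-2}t^{\beta+\gamma}$, we have $w(t)L\phi(t)=c\int_0^\infty K(t,t')\phi(t')\,\dd t'$, where
\[
K(t,t')=\int_0^{\min(t,t')}(t-s)^{\gamma-1}(t'-s)^{\gamma-1}h(s)^{q-2}s^\beta\,\dd s
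\]
is symmetric and strictly positive. As $\phi_1\ge0$ is not identically zero, $\phi_1=L\phi_1>0$ almost everywhere. Lemma~\ref{lem:reg} gives $t\phi_1+|\phi_2|\le Cf$. Thus $L|\phi_2|\le CLf\le Cf$, and
\begin{equation}\label{eq:finite}
\int_0^\infty\phi_1|\phi_2|\,w\,\dd t\le C\int_0^\infty f^p\,t^{\beta+\gamma-1}\dd t<\infty.
\end{equation}
Let $\kappa\in\R$ and $\phi=\phi_2-\kappa\phi_1$, with positive and negative parts $\phi^\pm$. From $L\phi=\phi$, we obtain
\[
L\phi^+-\phi^+=L\phi^--\phi^-=\min(L\phi^+,L\phi^-).
\]
One of the functions $\phi^\pm$, which we call $\tilde\phi$, is bounded by $|\phi_2|$. By symmetry of $K$ and \eqref{eq:finite},
\[
\int\phi_1\,(L\tilde\phi)\,w\,\dd t=\int\phi_1\,\tilde\phi\,w\,\dd t<\infty.
\]
Therefore $\min(L\phi^+,L\phi^-)=0$ almost everywhere. Since $K>0$, either $\phi^+=0$ or $\phi^-=0$. This holds for every $\kappa$, so $\phi_2/\phi_1$ is a constant $R$, that is,
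\[
(R+t)f'+(\alpha+\gamma)f=0.
\]
As $f>0$ and $f'<0$, we have $R\ge0$ and $f=c\,(R+t)^{-\alpha-\gamma}$. The value $R=0$ is excluded by $f\in L^p(t^{\beta+\gamma-1}\dd t)$. \qed

\section{Symmetrization for non-integer exponents}\label{sec:sym}

For integers $j\ge1$ and $n\ge0$, let
\begin{equation}\label{eq:Phi}
\Phi_j(n)=\sum_{i\ge j+1}(-1)^{i-j-1}\binom ni=
\begin{cases}\binom{n-1}{j}&\text{if }n\ge1,\\ 0&\text{if }n=0.\end{cases}
\end{equation}
A power $u^q$, with $j<q<j+1$, is an average of $\Phi_j$ evaluated at Poisson random variables. The main step is to show that $\Phi_j$ can replace the product of indicator functions in the proof of the Brascamp--Lieb--Luttinger inequality \cite{BLL74}, in spite of the alternating signs in \eqref{eq:Phi}. To do so, we interpret the alternating sum as the dimension of a vector space.

\subsection{Volumes and boxes}

We define the \emph{boxes} of size $\mu\in(0,\infty)^n$ in $\R^n$ by induction on $n$. For $n=1$, they are the pairs $(c-\mu/2,c+\mu/2)$, $c\in\R$. For $\mu=(\mu',\mu_n)$, a box is the list of $2^n$ points obtained by placing a box of size $\mu'$ in each of the hyperplanes $\{x_n=c-\mu_n/2\}$ and $\{x_n=c+\mu_n/2\}$, for some $c\in\R$. The two smaller boxes are chosen independently.

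The boxes of size $\mu$ form an affine space of dimension $2^n-1$. Those contained in a given compact convex set form a compact convex subset of this space. The image of a box under $x\mapsto-x$, listed in the reverse order, is a box of the same size.

\begin{lemma}\label{lem:box}
The volume of a compact convex set $K\subset\R^n$ is the Lebesgue measure of the set of $\mu\in(0,\infty)^n$ such that $K$ contains a box of size $\mu$.
\end{lemma}

\begin{proof}
This is clear for $n=1$. For $n\ge2$ and fixed $\mu'$, the values of $c$ such that the section $K\cap\{x_n=c\}$ contains a box of size $\mu'$ form a compact interval $I_{\mu'}$, possibly empty. The set $K$ contains a box of size $(\mu',\mu_n)$ if and only if $\mu_n\le|I_{\mu'}|$. So the measure in the statement is $\int|I_{\mu'}|\,\dd\mu'$. By Fubini's theorem and the induction hypothesis, this equals $\int|K\cap\{x_n=c\}|\,\dd c$.
\end{proof}

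\subsection{Parallel sections of convex sets}

The nerve of a family of sets $C_1,\dots,C_n$ is the simplicial complex formed by the $J\subset\{1,\dots,n\}$ such that $\bigcap_{i\in J}C_i\ne\emptyset$. We use the classical fact that the nerve of finitely many convex subsets of $\R^D$, $D\ge1$, has no homology in degrees $\ge D$ (see \cite{We75}).

\begin{proposition}\label{prop:sections}
Let $K_1,\dots,K_n\subset\R^{k+1}\times\R$ be compact convex sets, symmetric with respect to the origin, and let $j\ge2^k$. Then
\[
V(\lambda)=\int_{\R^{k+1}}\Phi_j\Big(\sum_{i=1}^n\1_{K_i}(\xi,\lambda)\Big)\dd\xi
\]
is nonincreasing for $\lambda\ge0$.
\end{proposition}

\begin{proof}
Write $\xi=(\xi',c)\in\R^k\times\R$. For $\mu\in(0,\infty)^k$ and $\emptyset\ne J\subset\{1,\dots,n\}$, let $P_J^\mu$ be the set of $(c,\lambda)\in\R^2$ such that
\[
\Big\{\xi'\in\R^k\ :\ (\xi',c,\lambda)\in\bigcap_{i\in J}K_i\Big\}
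\]
contains a box of size $\mu$. The set $P_J^\mu$ is compact, convex and symmetric. By \eqref{eq:Phi} and Lemma~\ref{lem:box},
\[
V(\lambda)=\iint S^\mu(c,\lambda)\,\dd c\,\dd\mu,\qquad
S^\mu(c,\lambda)=\sum_{|J|\ge j+1}(-1)^{|J|-j-1}\1_{P_J^\mu}(c,\lambda).
\]
We fix $\mu$, omit it from the notations, and show that $\int S(c,\lambda)\,\dd c$ is nonincreasing.

For given $(c,\lambda)$, the sets $J$ with $(c,\lambda)\in P_J$ form the nerve of $n$ convex subsets of the space of boxes, whose dimension is $2^k-1\le j-1$. Denote by $\mathcal C_i$ the space of real $i$-chains of this nerve, spanned by its faces with $|J|=i+1$, and by $Y(c,\lambda)$ its space of $(j-1)$-cycles. The sequence
\[
\cdots\longrightarrow\mathcal C_{j+1}\longrightarrow\mathcal C_j\longrightarrow Y(c,\lambda)\longrightarrow0
\]
is exact, so $S(c,\lambda)=\dim Y(c,\lambda)$.

Let $Y$ be the space of $(j-1)$-cycles of the full simplex on $\{1,\dots,n\}$. For $z\in Y\setminus\{0\}$, let $P_z$ be the intersection of the $P_J$, where $J$ runs over the support of $z$. Then $P_z$ is compact, convex and symmetric, and
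\[
z\in Y(c,\lambda)\iff(c,\lambda)\in P_z.
\]

Fix $\lambda\ge\lambda'\ge0$. For $|J|=j$, write $\{c:(c,\lambda)\in P_J\}=[l_J,r_J]$, with $l_J=+\infty$ and $r_J=-\infty$ if this set is empty. Then $Y(c,\lambda)=Y^-(c)\cap Y^+(c)$, where
\begin{align*}
Y^-(c)&=\{z\in Y\ :\ l_J\le c\ \text{ for all $J$ in the support of }z\},\\
Y^+(c)&=\{z\in Y\ :\ r_J\ge c\ \text{ for all $J$ in the support of }z\}.
\end{align*}
Each of these two families is a finite chain of subspaces. Any two such chains admit a common adapted basis: there is a basis $\mathcal B$ of $Y$ such that every $Y^\pm(c)$ is spanned by a subset of $\mathcal B$. The same is then true for $Y(c,\lambda)$. Consequently, for all $c$,
\[
\dim Y(c,\lambda)=\sum_{z\in\mathcal B}\1_{P_z}(c,\lambda),\qquad
\dim Y(c,\lambda')\ge\sum_{z\in\mathcal B}\1_{P_z}(c,\lambda'),
\]
where the inequality follows from linear independence. The chord of the symmetric convex set $P_z$ at height $\lambda'$ is at least as long as the chord at height $\lambda$. Integrating in $c$ gives the result.
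\end{proof}

\subsection{Sliding intervals}

For $A\subset\R$, let $A^*$ be the centered interval with the same measure.

\begin{lemma}\label{lem:slide}
Let $\tau_1,\dots,\tau_n\in\R^k$, let $A_1,\dots,A_n$ be finite unions of bounded intervals, and let $\omega\ge0$ be bounded, radial and nonincreasing on $\R^k$. Set
\[
N(a,b)=\#\{i\ :\ a+b\cdot\tau_i\in A_i\},\qquad(a,b)\in\R\times\R^k,
\]
and define $N^*$ in the same way from the $A_i^*$. Then
\[
\iint\Phi(N)\,\omega(b)\,\dd a\,\dd b\le\iint\Phi(N^*)\,\omega(b)\,\dd a\,\dd b
\]
holds for $\Phi=\Phi_j$ with $j\ge2^k$, and for $\Phi=\1_{\{n\}}$.
\end{lemma}

\begin{proof}
By superposition and monotone convergence, we may assume $\omega=\1_{|b|\le R}$. Up to null sets, each $A_i$ is a disjoint union of closed intervals $[c_{il}-r_{il},c_{il}+r_{il}]$. As in \cite{BLL74}, we replace $c_{il}$ with $\lambda c_{il}$, and let $\lambda$ decrease from $1$. As long as the intervals which make up each $A_i$ do not overlap, $N$ coincides almost everywhere in $\{|b|\le R\}$ with $\sum_{i,l}\1_{K_{il}}(a,b,\lambda)$, where
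\[
K_{il}=\{(a,b,\lambda)\ :\ |a+b\cdot\tau_i-\lambda c_{il}|\le r_{il},\ |b|\le R,\ |\lambda|\le1\}.
\]
These sets are compact, convex and symmetric. For $\Phi=\Phi_j$, the integral does not decrease during this motion, by Proposition~\ref{prop:sections}. For $\Phi=\1_{\{n\}}$, the integral is a sum of volumes of sections of the symmetric convex sets $K_{1l_1}\cap\dots\cap K_{nl_n}$, and the same conclusion follows from the Brunn--Minkowski inequality.

When two intervals of the same $A_i$ meet, we merge them and restart. After finitely many steps, every $A_i$ has become $A_i^*$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:sym}}

There is a sequence of iterated Steiner symmetrizations of $f$ which converges to $f^*$ in $L^p$ (see \cite{BLL74,VS06}). Since $T$ is bounded and commutes with rotations, it suffices to prove $\|Tf\|_q\le\|Tf^\#\|_q$, where $f^\#$ is the Steiner symmetrization in the direction $e_d$. The map $f\mapsto f^\#$ is continuous on the nonnegative functions of $L^p$. So we may assume that $f$ is a step function, built on finitely many bounded rectangular cells with sides parallel to the axes.

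Almost every $k$-plane is a graph $\{(x'+\tau,a+b\cdot\tau):\tau\in E\}$. Here $E$ is a $k$-dimensional subspace of $\R^{d-1}$, $x'\in\R^{d-1}$ is orthogonal to $E$, $a\in\R$, and $b\in E\simeq\R^k$. The squared length of the projection of $e_d$ onto the direction of the plane is $|b|^2/(1+|b|^2)$. Under $\dd F$, it has the Beta distribution with parameters $(k/2,m/2)$. Hence
\[
\dd F=c\,(1+|b|^2)^{-d/2}\,\dd b\,\dd E.
\]
Moreover, the area element on the plane is $(1+|b|^2)^{1/2}\dd\tau$, and $\dd y=(1+|b|^2)^{-1/2}\dd x'\,\dd a$. We obtain
\begin{equation}\label{eq:graph}
\|Tf\|_q^q=c\iint\Big(\iint u(a,b)^q\,\omega(b)\,\dd a\,\dd b\Big)\dd x'\,\dd E,
\end{equation}
where
\[
u(a,b)=\int_Ef(x'+\tau,a+b\cdot\tau)\,\dd\tau,\qquad \omega(b)=(1+|b|^2)^{(q-d-1)/2}.
\]
The weight $\omega$ is nonincreasing, because $q\le d+1$.

Fix $E$ and $x'$. The sets $A(\tau,\ell)=\{\eta\in\R:f(x'+\tau,\eta)>\ell\}$ are finite unions of bounded intervals. They are empty for $(\tau,\ell)$ outside a bounded set $\Omega\subset E\times(0,\infty)$, and
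\[
u(a,b)=\big|\{(\tau,\ell)\in\Omega\ :\ a+b\cdot\tau\in A(\tau,\ell)\}\big|.
\]
Replacing $f$ by $f^\#$ amounts to replacing each $A(\tau,\ell)$ by $A(\tau,\ell)^*$.

If $q$ is an integer, we expand $u^q$ as an integral over $\Omega^q$, and apply Lemma~\ref{lem:slide} with $n=q$ and $\Phi=\1_{\{n\}}$.

Otherwise, $j<q<j+1$ for some integer $j\ge2^k$. Let $(\tau_i,\ell_i)_i$ be a Poisson point process with intensity $r>0$ on $\Omega$, and define $N$ as in Lemma~\ref{lem:slide}, with $A_i=A(\tau_i,\ell_i)$. Then $N(a,b)$ is a Poisson variable with mean $ru(a,b)$. By \eqref{eq:Phi},
\[
\mathbb E\,\Phi_j\big(N(a,b)\big)=\Psi\big(ru(a,b)\big),\qquad
\Psi(v)=\sum_{i\ge j+1}(-1)^{i-j-1}\frac{v^i}{i!}.
\]
The function $\Psi$ is positive on $(0,\infty)$, since $\Phi_j\ge0$. It is $O(v^{j+1})$ at the origin, and $O(v^j)$ at infinity. Therefore
\[
\int_0^\infty\Psi(ru)\,r^{-q-1}\dd r=c_q\,u^q,\qquad0<c_q<\infty,
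\]
and Tonelli's theorem gives
\[
c_q\iint u^q\,\omega\,\dd a\,\dd b=\int_0^\infty\mathbb E\Big[\iint\Phi_j(N)\,\omega\,\dd a\,\dd b\Big]r^{-q-1}\dd r.
\]
We apply Lemma~\ref{lem:slide} to each realization of the process, and conclude by \eqref{eq:graph}. \qed

\section{End of the proof of Theorem~\ref{theo:main}}\label{sec:end}

Assume (ii) or (iii), and let $\Lambda$ be the best constant in \eqref{eq:main}. By Theorem~\ref{theo:sym}, there are radial nonincreasing functions $f_n\ge0$ with $\|f_n\|_p=1$ and $\|Tf_n\|_q\to\Lambda$. We extract an extremizer by the method of \cite{Li83}. With the notations \eqref{eq:IJ}, set
\[
u_n(\tau)=e^{\tau(\beta+\gamma)/p}f_n(e^\tau),\qquad v_n(\tau)=e^{\tau\beta/q}\,\I f_n(e^\tau).
\]
Up to fixed constants, $\|u_n\|_{L^p(\R)}$ and $\|v_n\|_{L^q(\R)}$ are equal to $\|f_n\|_p$ and $\|Tf_n\|_q$. By monotonicity of $f_n$, the sequence $u_n$ is also bounded in $L^\infty(\R)$. Formula \eqref{eq:hscal} becomes
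\begin{equation}\label{eq:conv}
v_n(\tau)=\int_0^\infty u_n(\tau+r)\,\Theta(r)\,\dd r,\qquad\Theta(r)=(1-e^{-r})^{\gamma-1}e^{-r\beta/q},
\end{equation}
and $\Theta\in L^1(0,\infty)$. Since $q>p$,
\[
\|v_n\|_q\le\|\Theta\|_1\|u_n\|_p^{p/q}\|u_n\|_\infty^{1-p/q},
\]
so $\|u_n\|_\infty$ is bounded away from zero. After dilating $f_n$, we may assume $f_n(1)\ge c>0$. By Helly's selection theorem, a subsequence converges pointwise on $(0,\infty)$ to a nonincreasing function $f\ne0$. Dominated convergence in \eqref{eq:conv} shows that $Tf_n\to Tf$ almost everywhere.

Let $\vartheta=\|f\|_p^p\in(0,1]$. The Brezis--Lieb lemma \cite{BrLi83}, applied to $f_n$ and to $Tf_n$, gives $\|f_n-f\|_p^p\to1-\vartheta$ and
\[
\Lambda^q=\|Tf\|_q^q+\lim_{n\to\infty}\|T(f_n-f)\|_q^q\le\Lambda^q\big(\vartheta^{q/p}+(1-\vartheta)^{q/p}\big).
\]
As $q>p$, we have $\vartheta=1$, and $f$ is an extremizer. It solves \eqref{eq:EL}, so by Theorem~\ref{theo:radial}, it coincides with $f_\si$ up to a dilation and a constant factor. Hence $\Lambda=C_\si$. \qed

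\begin{remark}
The assumptions (ii) and (iii) enter this section only through Theorem~\ref{theo:sym}. The remaining cases of the conjecture would therefore follow from the inequality $\|Tf\|_q\le\|Tf^*\|_q$ for the corresponding exponents.
\end{remark}

\end{document}
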